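\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Asymptotically perfect binary linear codes of covering radius $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{94B75, 51E22, 05C35}

\begin{abstract}
A counting argument shows that a binary linear code with redundancy $r$ and
covering radius $2$ has length at least $(1-o(1))2^{(r+1)/2}$.  We prove that
this bound is asymptotically sharp, so that the covering density can be made to
tend to $1$.  This settles the radius $2$ case of a problem in Green's list, and
it also determines the asymptotic size of the largest abelian Cayley graphs of
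diameter $2$.  The main step is to construct a family of affine subspaces whose
pairwise sums are kept disjoint by characters which are constant on them.
\end{abstract}

\maketitle


\section{Introduction}
Let $r$ be a positive integer.  A set $A$ of nonzero vectors in $\F_2^r$ is
\textit{saturating} if every nonzero vector outside $A$ is the sum of two
elements of $A$.  Equivalently, the elements of $A$ are the columns of a
parity-check matrix for a binary linear code with redundancy $r$ and covering
radius at most $2$ (see \cite{CHLL}).  We write $\ell(r)$ for the smallest size
of a saturating set in $\F_2^r$.

If $A$ is saturating and $|A|=n$, then the \textit{density}
$\bigl(1+n+\binom n2\bigr)/2^r$ of the corresponding code is at least $1$.  Hence
\begin{equation}\label{lower}
\ell(r)\ge (1-o(1))\,2^{(r+1)/2}.
\end{equation}
More generally, let $f(R)$ be the smallest limiting density of a sequence of
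binary linear codes with covering radius $R$ and length tending to infinity.
The Hamming codes show that $f(1)=1$.  Problem~40 in Green's list \cite{Green}
asks how $f(R)$ behaves, and the discussion there singles out the question of
whether $f(2)=1$.  For nonlinear codes the answer is yes, by a construction of
Struik \cite{Struik}.  For linear codes the following bounds have been obtained:
\begin{itemize}
\item $f(2)\le 729/512\approx 1.4238$, which is the bound quoted in \cite{Green}
(see \cite{GDT,DD})
\item $f(2)\le 169/128\approx 1.3203$, due to Davydov, Marcugini and Pambianco
\cite{DMP}.
\end{itemize}
These bounds come from lifting one good short code to an infinite family.  Every
such bound known to us, including later numerical refinements, stays well above
$1$.  We will show that $f(2)=1$, and that there is no need to pass to a
subsequence of redundancies:

\begin{thm} \label{main}
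As $r\to\infty$ we have $\ell(r)=(1+o(1))\,2^{(r+1)/2}$.  In particular,
$f(2)=1$.
\end{thm}

By a \textit{flat} in a vector space we mean a coset of a subspace.  We will
deduce Theorem~\ref{main} from an exact tiling by sums of flats:

\begin{thm} \label{tiling}
Let $c$ be a power of $2$, and put $N=2^c$.  There exist a finite
$\F_2$-vector space $V$, a subspace $V_0$ of codimension $c$, and flats
$X_1,\dots,X_N$ in $V$ of equal dimension, such that the sets $X_k+X_l$ with
$k<l$ have codimension $2c-1$ and form a partition of\/ $V\setminus V_0$.
\end{thm}

The idea behind Theorem~\ref{tiling} has a parallel in the work of Scherr and Zieve
\cite{SZ} on planar monomials in characteristic $2$.  They need two large subsets
of a finite field to be disjoint, although a count would suggest that the sets
meet.  They prove disjointness by showing that a cubic character is constant on
the solutions of an auxiliary equation.  We use additive
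characters, and we start from the characters and build the sets around them.
Whenever $X_k+X_l$ and $X_{k'}+X_{l'}$ might meet, we arrange for some character
to be constant on each of the four flats, with the product of the four values
being $-1$.  Most of our characters are constant on only a few of the flats,
which is what allows us to have enough of them.  No theorem from \cite{SZ} is
needed in the proof.

Two ingredients have earlier sources.  Replacing the columns of a
parity-check matrix by flats is the basis of the lifting constructions in
\cite{GDT,DD}.  To treat even $r$, where the optimal length is not close to a
power of $2$, we use a construction of Kabatyanskii and Panchenko \cite{KP}.

The next section contains the proofs of both theorems.  In
Section~\ref{secapps} we apply Theorem~\ref{main} to abelian Cayley graphs and
to nonlinear codes of arbitrary length.  We do not determine $f(R)$ for any
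$R\ge 3$.


\section{Proof of Theorem~\ref{main}}  \label{secmain}

We begin with Theorem~\ref{tiling}, and then give three lemmas which convert the
tiling into a saturating set.

\begin{proof}[Proof of Theorem~\ref{tiling}]
By a \textit{check} on a set $S$ we mean a function from a subset of $S$ to
$\F_2$.  A check \textit{sees} a pair of distinct points if it is defined at both
of them.  We claim that every $c$-dimensional affine space $S$ over $\F_2$
carries a finite family of checks $(h_i)_{i\in I}$ with the following properties:
\begin{enumerate}
\item the number of checks defined at a given point depends only on $c$;
\item every pair of distinct points is seen by exactly $c-1$ checks;
\item for each nonzero translation $a$ of $S$ and each $g\in\F_2^I$, there is
exactly one unordered pair $\{k,k+a\}$ such that $h_i(k)+h_i(k+a)=g_i$ for every
check $h_i$ which sees this pair.
\end{enumerate}

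We prove the claim by induction on the power of two $c$.  If $c=1$ then $S$
contains just one pair, and the empty family works.  Now suppose $c>1$, and
identify $S$ with $F^2$, where $F$ is the field of order $2^{c/2}$.  By a line we
mean an affine line over $F$, so that each line is an affine space of dimension
$c/2$ over $\F_2$.  Our family consists of checks of two kinds.  The checks of
the first kind are defined on all of $S$: they are the $c/2$ coordinates, in some
$\F_2$-basis of $F$, of the function
\[
P(k_1,k_2):=k_1k_2.
\]
For the second kind we take, for each line $L$, a separate copy of the family
which the inductive hypothesis provides on $L$.  These checks are undefined
outside $L$.

Property (1) holds because each point lies on $|F|+1$ lines.  Two distinct points
lie on a unique line, so they are seen by $c/2$ checks of the first kind and by
$c/2-1$ checks of the second kind.  This gives (2).  To prove (3), write
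$a=(a_1,a_2)$.  The conditions coming from the checks of the first kind say that
\[
P(k)+P(k+a)=a_2k_1+a_1k_2+a_1a_2
\]
equals an element of $F$ determined by $g$.  Since $a\ne 0$, the solutions $k$
form a line $L$, and this line is invariant under translation by $a$.  The only
other checks which see a pair contained in $L$ are those attached to $L$.  By the
inductive hypothesis, exactly one pair $\{k,k+a\}\subseteq L$ satisfies the
conditions coming from these checks.  This proves the claim.

Now take $S=\F_2^c$, and enlarge the family by adjoining the $c$ coordinate
functions on $S$.  Let $J$ be the index set of the enlarged family, put
$V:=\F_2^J$, and let $V_0$ be the subspace on which the $c$ new coordinates
vanish.  For each of the $N$ points $k\in S$, define
\[
X_k:=\{x\in V: x_i=h_i(k)\text{ whenever $h_i$ is defined at $k$}\}.
\]
These flats have equal dimension by (1).  If $k\ne l$ then any coordinate which
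is free on $X_k$ or on $X_l$ is also free on their sum, so that
\[
X_k+X_l=\{x\in V: x_i=h_i(k)+h_i(l)\text{ whenever $h_i$ sees $\{k,l\}$}\}.
\]
By (2), this flat has codimension $c+(c-1)$.  Finally, pick $x\in V$, and let
$a\in\F_2^c$ be the vector formed by its $c$ new coordinates.  If $x\in X_k+X_l$
then $k+l=a$.  Thus $x$ lies in none of the sums when $a=0$, and by (3) it lies
in exactly one of them when $a\ne 0$.
\end{proof}

\begin{remark}
When $c=4$, the proof gives sixteen flats of dimension $15$ in $\F_2^{26}$.
Their $120$ pairwise sums have dimension $19$, and indeed
$120\cdot 2^{19}=2^{26}-2^{22}$.  If all the checks in the claim were defined
everywhere, then they would form a perfect nonlinear function
$\F_2^c\to\F_2^{c-1}$.  Nyberg \cite{Nyberg} showed that there is no such
function when $c>2$, so partially defined checks are essential here.
\end{remark}

The union of the flats $X_k$ is far too large for our purposes, since each vector
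in $X_k+X_l$ has many representations as a sum.  Our first lemma removes this
waste for all pairs at once.

\begin{lemma} \label{direct}
Let $D_1,\dots,D_N$ be subspaces of an $\F_2$-vector space $V$ of dimension
$d\ge 1$, and assume that $\dim(D_k\cap D_l)=z$ whenever $k\ne l$.  Pick any
integer $m\ge Nd$, and put $W:=\F_2^{2m+z}$.  Then there are subspaces
$E_1,\dots,E_N$ of\/ $V\times W$ such that $\dim E_k=\dim D_k+m$ and, for
$k\ne l$,
\[
E_k\cap E_l=0\qquad\text{and}\qquad E_k+E_l=(D_k+D_l)\times W.
\]
\end{lemma}

\begin{proof}
Write $K:=\F_{2^m}=\F_2(\theta)$.  Identify $V$ with the span of
$1,\theta,\dots,\theta^{d-1}$, and identify $W$ with $K\times K\times\F_2^z$.
Put $\theta_k:=\theta^{(k-1)d}$.  Since $m\ge Nd$, the sum of the subspaces
$\theta_1V,\dots,\theta_NV$ is direct.  It follows that, for each fixed $k$, the
sum of the subspaces $(\theta_k+\theta_l)V$ with $l\ne k$ is also direct.  For
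each $k<l$, choose an isomorphism $\iota_{kl}\colon D_k\cap D_l\to\F_2^z$.  Then
there are $\F_2$-linear maps $\rho_k\colon K\to\F_2^z$ such that, for all
$x\in D_k\cap D_l$,
\[
\rho_k\bigl((\theta_k+\theta_l)x\bigr)=
\begin{cases}
\iota_{kl}(x) & \text{if $l>k$,}\\
0 & \text{if $l<k$.}
\end{cases}
\]
We define
\[
E_k:=\bigl\{\bigl(x,\ t,\ \theta_kt+\theta_k^2x,\ \rho_k(t)\bigr):
x\in D_k,\ t\in K\bigr\},
\]
which is a subspace of dimension $\dim D_k+m$.

Suppose $k<l$, and consider a vector in $E_k\cap E_l$ whose first two entries are
$x$ and $t$.  Then $x\in D_k\cap D_l$.  Comparing third entries gives
$(\theta_k+\theta_l)t=(\theta_k+\theta_l)^2x$, so that $t=(\theta_k+\theta_l)x$.
Comparing fourth entries now gives $\iota_{kl}(x)=0$, whence $x=t=0$.  Therefore
$E_k\cap E_l=0$, and
\[
\dim(E_k+E_l)=\dim D_k+\dim D_l+2m=\dim(D_k+D_l)+\dim W.
\]
Since $E_k+E_l$ is contained in $(D_k+D_l)\times W$, the two spaces are equal.
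\end{proof}

Theorem~\ref{tiling} and Lemma~\ref{direct} are all that we need for odd $r$.
For even $r$ we will use the following form of the construction in \cite{KP}, for
which we include a proof.  Two vectors in $\F_2^n$ are \textit{neighbors} if they
differ in exactly one coordinate.

\begin{lemma} \label{color}
Fix $\eps>0$ and a positive integer $M$.  For every sufficiently large $n$ there
exist a ring $\Gamma$, which is a product of two finite fields of order at least
$M$, and a map $\kappa\colon\F_2^n\to\Gamma$, such that
$n\le(1+\eps)|\Gamma|$ and $\kappa$ maps the set of neighbors of each vector onto
$\Gamma$.
\end{lemma}

\begin{proof}
Say that a finite abelian group $\Gamma$ is \textit{$n$-good} if there is a map
$\kappa\colon\F_2^n\to\Gamma$ which sends the neighbors of each vector onto
$\Gamma$.  This property persists if we increase $n$ or replace $\Gamma$ by a
group of smaller order.  Write $\pi(w)\in\F_2$ for the sum of the coordinates of
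$w$.

If $\Gamma$ is $n$-good via $\kappa$, then $\Gamma\times\F_2^t$ is $2^tn$-good.
To see this, split a vector into blocks $w_v\in\F_2^n$ indexed by $v\in\F_2^t$,
and map it to $\bigl(\sum_v\kappa(w_v),\sum_v\pi(w_v)v\bigr)$.  Changing one
coordinate in the block $w_v$ adds $v$ to the second entry, and we can choose
this coordinate so as to give the first entry any desired value.  Taking $\Gamma$
trivial and $n=1$ shows that $\F_2^a$ is $2^a$-good.

If $p$ is prime and $\F_p$ is $n$-good via $\kappa$, then $\F_p^j$ is
$n(p^j-1)/(p-1)$-good.  This time we index the blocks by vectors $v$ representing
the one-dimensional subspaces of $\F_p^j$, and use the map
$\sum_v\kappa(w_v)v$.  Changing a suitable coordinate in $w_v$ adds any desired
multiple of $v$ to this sum.

Define $\delta>0$ by $(1+\delta)^2=1+\eps$.  By the prime number theorem, there
are an odd prime $p$ and an integer $a$ with $p\le 2^a\le(1+\delta)(p-1)$.  Then
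$\F_p$ is $2^a$-good, so the previous two paragraphs show that
$\F_p^j\times\F_2^t$ is $n$-good whenever $n\ge(1+\delta)p^j2^t$.  Since
$\log_2p$ is irrational, the numbers $j\log_2p$ with $j\ge M$ are dense modulo
$1$.  Hence for every sufficiently large $n$ there are $j,t\ge M$ such that
\[
(1+\delta)\,p^j2^t\le n\le(1+\delta)^2\,p^j2^t,
\]
and we may take $\Gamma=\F_{p^j}\times\F_{2^t}$.
\end{proof}

\begin{lemma} \label{balanced}
For any $\eps>0$, there are integers $u\ge 0$ of both parities for which
$\F_2^u$ has subsets $B$ and $B'$ of size at most $(1+\eps)2^{u/2}$ with
$B+B'=\F_2^u$.
\end{lemma}

\begin{proof}
The even integer $u=0$ works.  To obtain an odd $u$, let $s$ be a large integer
and put $n:=\lfloor 2^{s+1/2}\rfloor$.  Apply Lemma~\ref{color} with $\eps/2$ in
place of $\eps$, and let $C$ be a smallest fiber of $\kappa$.  Then every vector
in $\F_2^n$ has a neighbor in $C$, and if $s$ is large enough then
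\[
|C|\le(1+\eps/2)\,2^n/n\le(1+\eps)\,2^{n-s-1/2}.
\]
Put $u:=2n-2s-1$, and write $\F_2^u=\F_2^n\times\F_2^{n-2s-1}$.  Let $B$ be the
set of vectors whose first component has weight $1$, and let $B':=C\times\{0\}$.
Then $B+B'=\F_2^u$ and $|B'|\le(1+\eps)2^{u/2}$, and also
$|B|=2^{n-2s-1}n\le 2^{u/2}$.
\end{proof}

With these lemmas in hand, we can construct our saturating sets.

\begin{proof}[Proof of Theorem~\ref{main}]
In view of \eqref{lower}, only the upper bound remains to be proved.  Fix
$\eps>0$ and a power of two $c$.  Let $N$, $V$, $V_0$ and $X_1,\dots,X_N$ be as
in Theorem~\ref{tiling}, and write $X_k=x_k+D_k$ where $D_k$ is a subspace of
$V$.  Let $u$, $B$ and $B'$ be as in Lemma~\ref{balanced}, with $u$ of either
parity, and put $U:=\F_2^u$.  Allowing repetitions, we may write
$B=\{b_1,\dots,b_n\}$ and $B'=\{b'_1,\dots,b'_n\}$ with $n\le(1+\eps)2^{u/2}$.

Let $\mathcal P$ be the set of $2$-element subsets of $\{1,\dots,N\}$, and put
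$V':=V\times U^{\mathcal P}$.  Define
\[
D'_k:=D_k\times\{w\in U^{\mathcal P}: w_e=0\text{ whenever }k\in e\}.
\]
For $k\ne l$ we have
\[
D'_k+D'_l=(D_k+D_l)\times\{w\in U^{\mathcal P}: w_{\{k,l\}}=0\},
\]
which has codimension $2c-1+u$ in $V'$.  Since the subspaces $D'_k$ have equal
dimension, it follows that their pairwise intersections all have the same
dimension $z$.  For $1\le i\le n$, let $y_{k,i}:=(x_k,w)\in V'$, where
\[
w_e=\begin{cases}
b_i & \text{if $e=\{k,l\}$ with $k<l$,}\\
b'_i & \text{if $e=\{k,l\}$ with $k>l$,}\\
0 & \text{if $k\notin e$.}
\end{cases}
\]
If $k<l$ then the $\{k,l\}$-entry of $y_{k,i}+y_{l,j}$ is $b_i+b'_j$, and this
takes every value in $U$ as $i$ and $j$ vary.  Thus
\begin{equation}\label{cover}
\bigcup_{i,j}\,\bigl(y_{k,i}+y_{l,j}+D'_k+D'_l\bigr)
=(X_k+X_l)\times U^{\mathcal P}.
\end{equation}

Now apply Lemma~\ref{direct} to the subspaces $D'_k$ of $V'$, with any
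$m\ge N\dim V'$.  We obtain subspaces $E_k$ of the space $G:=V'\times W$, whose
dimension is $r:=\dim V'+z+2m$.  The $E_k$ have equal dimension, and for $k\ne l$
the sum $E_k+E_l$ is direct and has codimension $2c-1+u$.  Therefore
\[
2\dim E_k=r-2c+1-u.
\]
In particular $r\equiv u+1\pmod 2$, and as $m$ varies we obtain every
sufficiently large $r$ of this parity.  Let $A_1$ be the union of the $Nn$ flats
$(y_{k,i},0)+E_k$, so that
\[
|A_1|\le 2^c\cdot n\cdot 2^{(r-2c+1-u)/2}\le(1+\eps)\,2^{(r+1)/2}.
\]
Since $E_k+E_l=(D'_k+D'_l)\times W$, equation \eqref{cover} shows that $A_1+A_1$
contains $(X_k+X_l)\times U^{\mathcal P}\times W$ for all $k<l$.  By
Theorem~\ref{tiling}, it follows that $A_1+A_1$ contains every vector of $G$
outside the subspace $G_0:=V_0\times U^{\mathcal P}\times W$.

The subspace $G_0$ has dimension $r-c$, so we can write $G_0=G_1\oplus G_2$
where $G_1$ and $G_2$ have dimension at most $(r-c+1)/2$.  Every vector of $G$ is
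then a sum of two elements of $A_1\cup G_1\cup G_2$, so the nonzero elements of
this union form a saturating set.  As $u$ may have either parity, we conclude
that
\begin{equation}\label{upper}
\ell(r)\le\bigl(1+\eps+2^{1-c/2}\bigr)\,2^{(r+1)/2}
\end{equation}
for all sufficiently large $r$.  The result follows upon letting $\eps\to 0$ and
$c\to\infty$.
\end{proof}


\section{Cayley graphs and nonlinear codes}  \label{secapps}

In this final section we treat two related covering problems, in which the
parameter may be any large integer.  In each case a single saturating set of
density close to $1$ yields good examples for all large values of the parameter.
We will use Theorem~\ref{main} in the following form:

\begin{lemma} \label{seed}
For any $\eps>0$, there exist $r$ and vectors $a_1,\dots,a_N\in\F_2^r$ such that
$N^2\le(1+\eps)2^{r+1}$ and every vector in $\F_2^r$ equals $a_k+a_l$ for some
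$k\ne l$.
\end{lemma}

\begin{proof}
For large $r$, list the elements of a smallest saturating set, followed by two
copies of the zero vector.
\end{proof}

Let $AC(d)$ be the largest order of a Cayley graph on an abelian group which has
degree at most $d$ and diameter at most $2$.  Counting sums of two generators
gives $AC(d)\le d^2/2+O(d)$.  Macbeth, \v{S}iagiov\'a and \v{S}ir\'a\v{n}
\cite{MSS} proved that $AC(d)\ge(3/8-o(1))d^2$.  Pott and Zhou \cite{PZ} raised
the constant to $25/64$, and to $4/9$ for certain special $d$.  By attaching
lines of an affine plane to the vectors in Lemma~\ref{seed}, which is a standard
device in this problem, we obtain the correct constant:

\begin{prop} \label{cayley}
As $d\to\infty$ we have $AC(d)=(1/2+o(1))\,d^2$.
\end{prop}

\begin{proof}
Fix $\eps>0$, and let $a_1,\dots,a_N\in\F_2^r$ be as in Lemma~\ref{seed}.  For
large $d$, let $p$ be the largest prime not exceeding $d/N$, so that $p\ge N$ and
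$p=(1-o(1))d/N$.  The subspaces $L_k:=\{(t,kt):t\in\F_p\}$ with $1\le k\le N$ are
distinct, so any two of them span $\F_p^2$.  Hence the set
\[
S:=\bigcup_{k=1}^N\,\{a_k\}\times L_k
\]
satisfies $S+S=\F_2^r\times\F_p^2$.  Moreover $S=-S$ and $|S|\le Np\le d$.  The
nonzero elements of $S$ therefore define a Cayley graph of degree at most $d$ and
diameter at most $2$, whose order is
\[
2^rp^2\ge\frac{N^2p^2}{2(1+\eps)}=\frac{(1-o(1))\,d^2}{2(1+\eps)}.\qedhere
\]
\end{proof}

Next let $K(n,2)$ be the smallest size of a subset of $\F_2^n$, not necessarily
linear, which has covering radius at most $2$.  Counting gives
$K(n,2)\ge(1-o(1))2^{n+1}/n^2$, and the codes in \cite{Struik} attain this bound
along a sparse sequence of lengths.  In fact it is attained for all lengths:

\begin{prop} \label{nonlinear}
As $n\to\infty$, the space $\F_2^n$ can be partitioned into $(1/2-o(1))n^2$ codes
of covering radius at most $2$.  In particular,
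$K(n,2)=(1+o(1))\,2^{n+1}/n^2$.
\end{prop}

\begin{proof}
Fix $\eps>0$, and let $a_1,\dots,a_N\in\F_2^r$ be as in Lemma~\ref{seed}.  For
large $n$, put $n':=\lfloor n/N\rfloor$, and let
$\kappa\colon\F_2^{n'}\to\Gamma$ be given by Lemma~\ref{color} with $M=N$.  Since
both factors of $\Gamma$ have order at least $N$, there are elements
$\theta_1,\dots,\theta_N\in\Gamma$ whose pairwise differences are units.  Split
each $w\in\F_2^n$ into blocks $w_1,\dots,w_N\in\F_2^{n'}$, ignoring any leftover
coordinates, and define
\[
\sigma(w):=\Bigl(\sum_k\pi(w_k)a_k,\ \sum_k\kappa(w_k),\
\sum_k\theta_k\kappa(w_k)\Bigr)\in\F_2^r\times\Gamma\times\Gamma,
\]
where $\pi(w_k)$ is the sum of the coordinates of $w_k$.

Pick any $w\in\F_2^n$ and any $(a,\gamma,\gamma')\in\F_2^r\times\Gamma\times\Gamma$.
Choose $k\ne l$ with $a=a_k+a_l$.  Since $\theta_k-\theta_l$ is a unit, there are
$\delta_k,\delta_l\in\Gamma$ with $\delta_k+\delta_l=\gamma$ and
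$\theta_k\delta_k+\theta_l\delta_l=\gamma'$.  By changing one coordinate in each
of $w_k$ and $w_l$, we can add $\delta_k$ to $\kappa(w_k)$ and $\delta_l$ to
$\kappa(w_l)$.  These two changes add $(a,\gamma,\gamma')$ to $\sigma(w)$.  Thus
$\sigma$ is surjective, and each of its fibers has covering radius at most $2$.
The number of fibers is
\[
2^r|\Gamma|^2\ge\frac{(Nn')^2}{2(1+\eps)^3}\ge\frac{(n-N)^2}{2(1+\eps)^3},
\]
and the result follows because $\eps$ is arbitrary.
\end{proof}

\begin{remark}
The estimate for $K(n,2)$ does not depend on the linearity of the initial code.
One could also obtain it by running the same argument with one of Struik's codes,
although we have not seen this recorded.  On the other hand, the proof of
Proposition~\ref{cayley} does require a linear code.
\end{remark}

Our codes are of asymptotic interest only.  The bound \eqref{upper} first
improves on the bounds quoted in the introduction when $c=8$, and in that case
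our proof needs $r$ to exceed three million.  It would be interesting to know how
quickly $\ell(r)/2^{(r+1)/2}$ tends to $1$.  The proof of Theorem~\ref{tiling}
uses characteristic $2$ in an essential way, since there the sum of two points
determines the direction of the line joining them.  We have not found an analogue
in odd characteristic, nor one for sums of three or more flats.  In particular,
we cannot decide whether $f(3)=1$, or whether $f(R)$ is bounded as $R\to\infty$.


\end{document}
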